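\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ag}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[Two-dimensional compressible Euler equations]{The Sharp Sobolev Threshold for Two-Dimensional Compressible Euler Equations with Vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional compressible Euler equations with initial velocity and logarithmic density in $H^s$ and initial specific vorticity $w_0$ in $H^\sigma$, where $1<\sigma<s\le2$. Let $s_*(\sigma)=\max\{\frac74,\frac32+\frac{2}{5+2\sigma}\}$. We prove local well-posedness for $s>s_*(\sigma)$. For $\frac32<s<s_*(\sigma)$ we construct arbitrarily small data which have no $H^s$ solution on any time interval.

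In particular, the hypothesis $\nabla w_0\in L^8$ in Zhang's theorem \cite{Z3} can be removed, $\sigma=\frac32$ is the least exponent that allows every $s>\frac74$, and $s\ge\frac{25}{14}$ allows every $\sigma>1$. The positive result rests on a Strichartz estimate proved without characteristic energy estimates. The negative result comes from a sound pulse which steepens inside a thin shear layer.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
In terms of the velocity $\bv$ and the logarithmic density $\rho=\log\varrho$, the Cauchy problem for a compressible ideal fluid in the plane is
\begin{equation}\label{CE}
\begin{cases}
\rho_t+\bv\cdot\nabla\rho=-\dv\bv,\\
\bv_t+\bv\cdot\nabla\bv+p'(e^\rho)\nabla\rho=0,\qquad t>0,\ x\in\R^2,\\
(\bv,\rho)|_{t=0}=(\bv_0,\rho_0).
\end{cases}
\end{equation}
We take $p(\varrho)=\varrho^\gamma/\gamma$ with $\gamma\ge1$. The factor $1/\gamma$ can be removed by rescaling $t$ and $\bv$. The vorticity and the specific vorticity are
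\[
\omega=\curl\bv,\qquad w=e^{-\rho}\omega .
\]
We ask for which $(s,\sigma)$ the problem is well-posed with $(\bv_0,\rho_0)\in H^s$ and $w_0\in H^\sigma$.

For incompressible flow in the plane, vorticity in $H^\sigma$ gives well-posedness if $\sigma>1$, by Kato and Ponce \cite{KP}. Bourgain and Li \cite{BL} proved ill-posedness at $\sigma=1$.

For irrotational flow, \eqref{CE} is a quasilinear wave equation. Bahouri and Chemin \cite{BC} and Tataru \cite{T1,T3} went below the classical condition $s>2$ by means of Strichartz estimates with a loss of derivatives. Smith and Sogge \cite{SS} and Smith and Tataru \cite{ST0} showed that such losses are unavoidable for general rough metrics. Klainerman and Rodnianski \cite{KR} exploited the equation satisfied by the metric, and Smith and Tataru \cite{ST} reached $s>\frac74$ in two dimensions. For counterexamples we refer to Lindblad \cite{L} and Ohlmann \cite{Oh}.

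For general flows, the classical theory \cite{M} requires $s>2$. Starting from the wave-transport formulation of Luk and Speck \cite{LS}, rough solutions in three dimensions were constructed in \cite{DLS,W,AZ}. In two dimensions, Zhang \cite{Z1,Z2} obtained all $s>\frac74$ for $w_0\in H^{\frac74+}\cap\dot W^{1,\infty}$ or $w_0\in H^2$. The best result known to us is Zhang's recent theorem \cite{Z3}, which assumes
\begin{equation}\label{Zh}
(\bv_0,\rho_0)\in H^{\frac74+},\qquad w_0\in H^{\frac32},\qquad \nabla w_0\in L^8 .
\end{equation}
An, Chen and Yin \cite{ACY} proved ill-posedness for $s<\frac74$. Both \cite{ACY} and \cite{Z3} leave open how much regularity the vorticity needs.

\subsection{Motivation}
The answer can be guessed as follows. A shear layer of width $\mu^{-1}$ traps sound of frequency $\lambda$ if its velocity has size $(\mu/\lambda)^2$. Its vorticity then has $H^\sigma$ norm $\mu^{\sigma+\frac52}\lambda^{-2}$. A trapped pulse of length $\lambda^{-1}$ with gradient of size one has $H^s$ norm $\lambda^{s-\frac32}\mu^{-\frac12}$. Both norms can be made small precisely when $s<\frac32+\frac2{5+2\sigma}$.

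Quadratic waveguides of this kind underlie the linear counterexamples of \cite{SS,ST0}. A uniform guide, however, does not suffice for nonlinear growth. It refocuses the pulse, and after two foci compression has turned into rarefaction, so the steepening cancels. We therefore vary the strength of the guide periodically along the layer. The pulse then has the same profile during almost all of its nonlinear interaction, and follows the Burgers equation.

The proof of well-posedness has three ingredients.
\begin{enumerate}
\item Sound rays cross particle paths. A ray therefore sees the vorticity through a weight which depends on one Lagrangian coordinate. We cut space-time into slabs adapted to this weight and prove an estimate without loss on each slab. This refines the subdivision of time in \cite{BC,T1,T3}.
\item We use the curvature decomposition of \cite{KR,ST}, and wave packets carried by curves as in \cite{ST}. Our curves are not sections of characteristic surfaces. They solve an ordinary differential equation at each fixed time. As a result, the rough factor in every error term is independent of the curve, and no characteristic energy estimate is needed.
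\item We propagate the regularity of $w$ through $\dv(e^{-\rho}\nabla w)$, which makes the $L^8$ condition unnecessary. A correction of this type is used in \cite{Z2} at the level of $H^2$.
\end{enumerate}

\subsection{Notations}
\begin{itemize}
\item We write $d=(\partial_t,\nabla)$, $\bT=\partial_t+\bv\cdot\nabla$, $\nabla^\perp=(-\partial_2,\partial_1)$, $|\nabla|=(-\Delta)^{\frac12}$ and $\ag{x}=(1+|x|^2)^{\frac12}$.
\item $P_\lambda$, $\lambda=1,2,4,\dots$, are the inhomogeneous Littlewood-Paley operators. Their symbols are real and radial, and are supported in $\frac\lambda2\le|\xi|\le2\lambda$ for $\lambda\ge2$. The spectrum of a function is the support of its spatial Fourier transform.
\item A smooth solution is one that lies in $H^m$ for all $m$.
\item In Sections 2--5, implicit constants depend only on $\gamma,s,\sigma$ and the bound $M_0$ for the data. The symbol $o(1)$ refers to $\lambda\to\infty$ and is uniform in the length $T$ of the time interval.
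\end{itemize}

\subsection{Statement of the result}
Define
\[
s_*(\sigma)=\max\Big\{\frac74,\ \frac32+\frac{2}{5+2\sigma}\Big\}.
\]

\begin{theorem}\label{A}
Let $1<\sigma<s\le2$ and $s>s_*(\sigma)$. For every $M_0$ there are $T,M_1>0$ such that the following holds for all data with
\begin{equation}\label{data}
\|\bv_0\|_{H^s}+\|\rho_0\|_{H^s}+\|w_0\|_{H^\sigma}\le M_0 .
\end{equation}
\begin{enumerate}
\item Problem \eqref{CE} has a solution $(\bv,\rho)\in C([0,T],H^s)\cap C^1([0,T],H^{s-1})$ with $w\in C([0,T],H^\sigma)$ and
\begin{equation}\label{concl}
\|\bv,\rho\|_{L^\infty_tH^s_x}+\|w\|_{L^\infty_tH^\sigma_x}+\|d\bv,d\rho\|_{L^4_tL^\infty_x}\le M_1 .
\end{equation}
\item It is the only solution with $(\bv,\rho)\in L^\infty([0,T],H^s)$.
\item The map $(\bv_0,\rho_0,w_0)\mapsto(\bv,\rho,w)$ is continuous from $H^s\times H^s\times H^\sigma$ to $C([0,T],H^s\times H^s\times H^\sigma)$.
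\end{enumerate}
\end{theorem}

\begin{theorem}\label{B}
Let $1<\sigma<s$ and $\frac32<s<s_*(\sigma)$. For every $M_0>0$ there are $C^\infty$ data satisfying \eqref{data} for which \eqref{CE} has no solution $(\bv,\rho)\in L^\infty([0,T],H^s)$, whatever the value of $T>0$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The case $\sigma=\frac32$ of Theorem \ref{A} removes the last condition in \eqref{Zh}. Since $s_*(\sigma)>\frac74$ for $\sigma<\frac32$, Theorem \ref{B} shows that the exponent $\frac32$ in \eqref{Zh} cannot be lowered. Since $s_*(1)=\frac{25}{14}$, every $\sigma>1$ is allowed once $s\ge\frac{25}{14}$.
\item Theorem \ref{A} is false for $\sigma\le1$. In that case $w_0$ can be unbounded, and transport of $w$ then contradicts \eqref{concl}.
\item The new range in Theorem \ref{B} is $s\ge\frac74$. For $s<\frac74$ see \cite{ACY}.
\item We do not decide the critical case $s=s_*(\sigma)$. Nor do we reprove the estimates for linear waves in \cite{Z3}; our linear estimate is Proposition \ref{Str}.
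\end{enumerate}
\end{remark}

\subsection{Outline of the paper}
Section 2 contains the energy estimates and uniqueness. Section 3 reduces Theorem \ref{A} to a Strichartz estimate. Section 4 develops the geometry needed for that estimate, and Section 5 proves it. Theorem \ref{B} is proved in Section 6.

\section{Structures and energy estimates}
\subsection{Good formulations}
Let $\gamma_0=\frac{\gamma-1}2$, let $c=e^{\gamma_0\rho}$ be the sound speed, and let $h=\int_0^\rho e^{\gamma_0r}dr$. Then $c=1+\gamma_0h$, and $\bU=(h,\bv)$ solves the symmetric hyperbolic system
\begin{equation}\label{sym}
\bT h+c\dv\bv=0,\qquad \bT\bv+c\nabla h=0,
\end{equation}
whose coefficients are affine in $\bU$. Smooth solutions satisfy $\bT w=0$ and $\bT\omega=-\omega\dv\bv$. It follows that $\Omega=e^{-\rho}\nabla w$ satisfies
\begin{equation}\label{Om}
\bT\Omega_i=\mathcal A_{ij}\Omega_j,\qquad \mathcal A_{ij}=\delta_{ij}\dv\bv-\partial_iv^j,\qquad \partial_i\mathcal A_{ij}=-(\nabla^\perp\omega)_j .
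\end{equation}
Our control parameter is
\[
\kappa(t)=1+\sum_\lambda\|P_\lambda\nabla\bU(t)\|_{L^\infty}.
\]

\subsection{Commutator and product estimates}
\begin{Lemma}\label{com}
Let $m\in C_c^\infty(\R^2)$ and $m_\lambda=m(-i\nabla/\lambda)$.
\begin{enumerate}
\item $\|[m_\lambda,f]\partial_jg\|_{L^\infty}\lesssim\|\nabla f\|_{L^\infty}\|g\|_{L^\infty}$.
\item If $r>0$, and $m$ vanishes near $0$ or $\lambda=1$, then
\[
\lambda^r\|[m_\lambda,f]\partial_jg\|_{L^2}\lesssim d_\lambda\big(\|\nabla f\|_{L^\infty}\|g\|_{H^r}+\|\nabla g\|_{L^\infty}\|\nabla f\|_{H^{r-1}}\big),
\]
where $\sum d_\lambda^2\le1$. The last term can be omitted if $r<1$.
\end{enumerate}
\end{Lemma}
Part (1) follows by writing out the kernel and integrating by parts. Part (2) is \cite[Lemma 2.100]{BCD}, whose proof uses only the support of $m$ and the decay of its kernel. We also use the product rules
\begin{equation}\label{prod}
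H^s\cdot H^r\subset H^r\quad(s>1,\ |r|\le s),\qquad H^{s'-1}\cdot L^2\subset H^{s'-2}\quad(1<s'<2).
\end{equation}

For continuous dependence we use a form of frequency envelopes, see \cite{IT}. Fix a small $\epsilon=\epsilon(s,\sigma)>0$. Call a sequence $\varpi$ admissible if $\varpi_1=1$ and $\varpi_\lambda\le\varpi_{2\lambda}\le2^\epsilon\varpi_\lambda$, and set
\[
\|f\|_{H^r_\varpi}^2=\sum_\lambda\varpi_\lambda^2\lambda^{2r}\|P_\lambda f\|_{L^2}^2 .
\]
The dyadic sums behind Lemma \ref{com}(2) converge geometrically, and so do those behind the first rule in \eqref{prod} when $|r|<s$. Hence these estimates hold with $H^r_\varpi$ and $H^{r-1}_\varpi$ in place of $H^r$ and $H^{r-1}$.

\subsection{Energy estimates}
\begin{theorem}\label{en}
Let $1<\sigma<s\le2$. Let $\bU$ be a smooth solution on $[0,T]$ with \eqref{data} and $\int_0^T\kappa\,dt\le1$. Then $|\rho|\lesssim1$, and for every admissible $\varpi$,
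\[
\|\bU(t)\|_{H^s_\varpi}\lesssim\|\bU(0)\|_{H^s_\varpi},\qquad \|\omega(t)\|_{H^\sigma_\varpi}\lesssim\|\omega(0)\|_{H^\sigma_\varpi}.
\]
\end{theorem}
\begin{proof}
The bound for $\rho$ follows from $\bT\rho=-\dv\bv$. To bound $\bU$, apply $P_\lambda$ to \eqref{sym} and use symmetry, Lemma \ref{com}(2) and Gronwall's inequality. In particular $\|\rho\|_{H^s}\lesssim1$.

We now drop $\varpi$ from the notation and put $r=\sigma-1\in(0,1)$. The transport equations give $\|w\|_{L^2}+\|\Omega\|_{L^2}\lesssim\|w_0\|_{H^1}\lesssim1$. Since $\curl\Omega=-\nabla^\perp\rho\cdot\Omega$, the rules \eqref{prod} with $\sigma<s'<s$ give
\begin{equation}\label{ell}
\|\omega\|_{H^\sigma}\simeq\|w\|_{L^2}+\|\Omega\|_{H^r}\lesssim\|w_0\|_{H^1}+\|\dv\Omega\|_{H^{r-1}} .
\end{equation}
Let $\Pi_fg$ be the paraproduct with $f$ at low frequency. The difference $\mathcal A_{ij}\Omega_j-\Pi_{\Omega_j}\mathcal A_{ij}$ is bounded in $H^r$ by $C\kappa\|\Omega\|_{H^r}$. By \eqref{Om},
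\[
\partial_i\Pi_{\Omega_j}\mathcal A_{ij}=\Pi_{\partial_i\Omega_j}\mathcal A_{ij}-\Pi_{\Omega_j}(\nabla^\perp\omega)_j .
\]
The first term is bounded in $H^{r-1}$ by $C\kappa\|\Omega\|_{H^r}$, because $r<1$. The second is bounded in $H^{r-1}$ by $C\|\Omega\|_{L^2}\|\omega\|_{H^\sigma}$, by Bernstein's inequality for the low-frequency factor. Apply $\dv P_\lambda$ to \eqref{Om} and use Lemma \ref{com}(2) with $r<1$. We obtain
\[
\frac{d}{dt}\|\dv\Omega\|_{H^{r-1}}^2\lesssim\kappa\,\|\dv\Omega\|_{H^{r-1}}\big(\|\Omega\|_{H^r}+\|\omega\|_{H^\sigma}\big).
\]
Now use \eqref{ell} and Gronwall's inequality.
\end{proof}

\subsection{Uniqueness of the solution}
The next lemma is the relative energy estimate of Dafermos \cite{Da} and DiPerna \cite{Di}.

\begin{Lemma}\label{rel}
Let $s>1$, and let $\bU\in L^\infty_tH^s_x$ solve \eqref{sym}. Let $\tilde\bU\in L^\infty_tH^s_x$ solve \eqref{sym} with a right-hand side $\mathbf R\in L^\infty_tL^2_x$, and assume $\nabla\tilde\bU\in L^1_tL^\infty_x$. If $|\rho|,|\bv|,|\tilde\rho|,|\tilde\bv|\le M$, then for $0<R\le\infty$,
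\begin{multline*}
\|(\bU-\tilde\bU)(t)\|_{L^2(|x|\le R-C_Mt)}\\
\le C_M\,e^{C_M\int_0^t\|\nabla\tilde\bU\|_{L^\infty}}\Big(\|(\bU-\tilde\bU)(0)\|_{L^2(|x|\le R)}+\int_0^t\|\mathbf R\|_{L^2}\Big).
\end{multline*}
\end{Lemma}
\begin{proof}
Let $\Phi''(\varrho)=p'(\varrho)/\varrho$. For a function $f$, write $f(\varrho|\tilde\varrho)=f(\varrho)-f(\tilde\varrho)-f'(\tilde\varrho)(\varrho-\tilde\varrho)$. Put $\bv'=\bv-\tilde\bv$ and $\mathcal E=\frac12\varrho|\bv'|^2+\Phi(\varrho|\tilde\varrho)\simeq|\bU-\tilde\bU|^2$. All the functions are bounded and lie in $H^1_{t,x}$, so the chain rule applies and gives
\begin{multline*}
\partial_t\mathcal E+\dv\big(\mathcal E\bv+(p(\varrho)-p(\tilde\varrho))\bv'\big)\\
=-\varrho\,\bv'\cdot(\bv'\cdot\nabla)\tilde\bv-p(\varrho|\tilde\varrho)\dv\tilde\bv+O(\mathcal E^{\frac12}|\mathbf R|).
\end{multline*}
The flux is $O(\mathcal E)$. Integrate over the cone and apply Gronwall's inequality.
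\end{proof}
In particular, part (2) of Theorem \ref{A} follows from part (1).

\section{Proof of Theorem \ref{A}}
\subsection{A reduction to smooth data}
\begin{proposition}\label{smooth}
Under the assumptions of Theorem \ref{A}, there is $T=T(M_0)>0$ such that all smooth data with \eqref{data} have a smooth solution on $[0,T]$ with $\int_0^T\kappa^4dt\le1$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{A} from Proposition \ref{smooth}]
By \eqref{prod} and composition estimates, we may measure data and solutions in the norm $\|\bU\|_{\mathcal X}=\|\bU\|_{H^s}+\|\omega\|_{H^\sigma}$. Mollifying $\bU(0)$ gives smooth data which converge in $\mathcal X$ and have uniformly bounded density and inverse density. Their solutions exist on a common interval.

A convergent sequence in $\mathcal X$ is bounded in $\mathcal X_\varpi$ for some admissible $\varpi$ tending to infinity. By Theorem \ref{en}, the solutions are then bounded in $L^\infty_t\mathcal X_\varpi$. By Lemma \ref{rel} they form a Cauchy sequence in $C_tL^2$, hence in $C_t\mathcal X$. The limit solves \eqref{CE}, and it inherits \eqref{concl} and the bounds of Theorem \ref{en}. The equation gives its $C^1_tH^{s-1}$ regularity. The same argument, applied to any convergent sequence of data, proves part (3).
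\end{proof}

\subsection{A bootstrap argument}
Since $s>s_*(\sigma)$, we can fix $\beta$ with
\[
\tfrac12<\beta<\min\{1,\sigma-\tfrac12\},\qquad s>\frac32+\frac1{3+\beta}.
\]
Given $\lambda$, let $S$ be a smooth radial cutoff to frequencies $|\xi|\le\lambda/100$, equal to one for $|\xi|\le\lambda/200$. Put $\bar\bv=S\bv$, $\bar h=Sh$ and $\bar c=1+\gamma_0\bar h$. Under the assumptions of Theorem \ref{en},
\begin{equation}\label{trunc}
\|(1-S)\bU\|_{L^\infty}\lesssim\min\{\kappa\lambda^{-1},\lambda^{-\frac34}\}.
\end{equation}

\begin{proposition}\label{Str}
There are $T_0,\epsilon_1,\lambda_0>0$ with the following property. Let $\bU$ be a smooth solution on $[0,T]$, $T\le T_0$, with \eqref{data} and $\int_0^T\kappa^4dt\le1$. Let $\lambda\ge\lambda_0$, and let $x=(y,z)$ be orthonormal coordinates with dual variables $\xi=(\eta,\zeta)$. Suppose that $u$ is smooth, has spectrum in $\{\frac\lambda2\le|\xi|\le2\lambda,\ |\eta|\le\epsilon_1\zeta\}$, and satisfies
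\begin{equation}\label{half}
(\partial_t+\bar\bv\cdot\nabla+i\bar c|\nabla|)u=f,\qquad\|u(t)\|_{L^2}\le1,\qquad\|f(t)\|_{L^2}\le\kappa(t).
\end{equation}
Then $\|u\|_{L^4_{[0,T]}L^\infty_x}\lesssim\lambda^{\frac12+\frac1{3+\beta}}$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{smooth} from Proposition \ref{Str}]
Assume that $\int_0^T\kappa^4dt\le1$ and $T\le T_0\le1$, so that Theorem \ref{en} applies. Let $\mathbf n$ be the multiplier with symbol $\xi/|\xi|$. Split $P_\lambda$ into finitely many smooth pieces $P$, each supported in a sector as in Proposition \ref{Str}, and put $u=P(h+\mathbf n\cdot\bv)$. By \eqref{sym}, Lemma \ref{com}(2) and \eqref{trunc}, a multiple $C^{-1}\lambda^su$ satisfies \eqref{half}.

The real and imaginary parts of $P_\lambda(h+\mathbf n\cdot\bv)$ give $P_\lambda h$ and $P_\lambda\mathbf n\cdot\bv$. The remaining part of $P_\lambda\bv$ is determined by $P_\lambda\omega$, and $\|P_\lambda\omega\|_{L^\infty}\lesssim\lambda^{1-\sigma}$. Combining this with Bernstein's inequality, we get for all $\lambda$
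\[
\|P_\lambda\nabla\bU\|_{L^4_tL^\infty_x}\lesssim\min\big\{T^{\frac14}\lambda^{\frac14},\ \lambda^{\frac32+\frac1{3+\beta}-s}+\lambda^{1-\sigma}\big\}.
\]
Hence $\|\kappa\|_{L^4(0,T)}\lesssim T^\theta$ for some $\theta>0$. For small $T$ this improves the assumption. A smooth solution continues as long as $\rho$ is bounded and $\nabla\bU\in L^1_tL^\infty_x$, see \cite{M}. A continuity argument finishes the proof.
\end{proof}

\section{Rays and wave fronts}
Throughout Sections 4 and 5 we work under the hypotheses of Proposition \ref{Str}. If $T\le\lambda^{-1}$, its conclusion follows from Bernstein's inequality. So assume $T>\lambda^{-1}$, and set
\[
N_0=\lambda^{\frac{1-\beta}{3+\beta}},\qquad N=\max\{N_0,T^{-\frac14}\},\qquad\mu=\ell^{-1}=(\lambda N)^{\frac12}.
\]
Then $N_0\le\lambda^{\frac17}$, $N\le\lambda^{\frac14}$, $\lambda\ell^2=N^{-1}$, and
\begin{equation}\label{par}
\mu^{1-\beta}\le NN_0,\quad\lambda\mu^{-1-\beta}\le N_0,\quad N_0\ell^{\frac12}=o(1),\quad\ell^{\frac32}\lambda^{\frac34}=o(1).
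\end{equation}
Our goal is the bound $\|u\|_{L^4_tL^\infty_x}\lesssim N_0^{1/4}\lambda^{3/4}$.

\subsection{A weight for the vorticity}
We remove the high frequencies of the vorticity from the velocity:
\[
B=\nabla^\perp\Delta^{-1}\sum_{\nu>\mu}P_\nu S\omega,\qquad V=\bar\bv-B .
\]
Then $\dv V=\dv\bar\bv$ and $\curl V=\sum_{\nu\le\mu}P_\nu\omega$. By Theorem \ref{en} and Bernstein's inequality, $|V-\bv|=o(1)$, $\bar c\simeq1$, and
\begin{equation}\label{coef}
\|\nabla(V,\bar h)\|_{L^\infty}\lesssim\min\{\kappa,\lambda^{\frac14}\},\qquad\|\nabla^2(V,\bar h)\|_{L^2_yL^\infty_z}\lesssim\lambda^{\frac34}.
\end{equation}
Let $a(t,x)$ be the $z$-component of the inverse of the flow map of $\bv$. Since $\int\kappa\,dt\le T^{3/4}$, the flow is uniformly bi-Lipschitz, and
\[
\bT a=0,\qquad|\nabla a-\nabla z|\lesssim T^{\frac34}.
\]
Let $\mathsf M$ be the uncentered maximal operator on $\R$.

\begin{Lemma}\label{weight}
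There is a function $Q\ge0$ on $\R$ with
\[
\|Q\|_{L^2}\lesssim N_0/N,\qquad\mathsf MQ\lesssim Q,\qquad Q(a)\lesssim\ag{(a-a')/\ell}^2Q(a'),
\]
such that, writing $Q$ also for $Q(a(t,x))$,
\[
|\nabla\curl V|\lesssim N\kappa+N^2Q,\qquad\lambda|B|\lesssim\kappa+NQ .
\]
\end{Lemma}
\begin{proof}
We start with a pointwise inequality in the style of Haj{\l}asz \cite{Ha}. Let
\[
Q_0(z)=\sum_\nu\nu^\beta\sup_{y'\in\R,\ |z'-z|\le1/\nu}\big(|P_\nu w_0|+\nu^{-1}|\nabla P_\nu w_0|\big)(y',z').
\]
By Bernstein's inequality in $y$ and Sobolev's inequality in $z$, the $\nu$-th term has $L^2$ norm $\lesssim\nu^{\beta+\frac12}\|P_\nu w_0\|_{L^2}$. Thus $\|Q_0\|_{L^2}\lesssim1$. Also $|w_0(x)-w_0(x')|\le|x-x'|^\beta(Q_0(z)+Q_0(z'))$. Since $w$ is transported and $\omega=e^\rho w$,
\[
|\omega(t,x)-\omega(t,x')|\lesssim\kappa|x-x'|+|x-x'|^\beta\big(Q_0(a(t,x))+Q_0(a(t,x'))\big).
\]
For $\nu\ge2$ the kernel of $P_\nu$ has mean zero. So we may subtract from $\omega$ its average over the disc of radius $1/\nu$ about $x$. Passing to Lagrangian coordinates in the resulting integrals gives
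\begin{equation}\label{omnu}
|P_\nu\omega|\lesssim\kappa\nu^{-1}+\nu^{-\beta}(k_\nu*Q_0)(a),\qquad k_\nu(a)=\nu\ag{\nu a}^{-2}.
\end{equation}
The same bound holds for $\nu^{-1}\nabla P_\nu\omega$ and $\nu\nabla\Delta^{-1}P_\nu S\omega$. Moreover $|\nabla P_1\omega|\lesssim\kappa$.

Following Rubio de Francia, define
\[
Q=\frac{N_0}N\sum_{i\ge0}\big(2\|\mathsf M\|_{L^2\to L^2}\big)^{-i}\mathsf M^i(k_\mu*Q_0).
\]
The first two properties of $Q$ are immediate. The third holds for $k_\mu*Q_0$ and is preserved by $\mathsf M$. For $\nu\le\mu$ we have $k_\nu\lesssim k_\nu*k_\mu$, so $k_\nu*Q_0\lesssim(N/N_0)Q$. For $\nu>\mu$ we have $k_\nu\le(\nu/\mu)k_\mu$, so $k_\nu*Q_0\le(\nu/\mu)(N/N_0)Q$. Now sum \eqref{omnu}, using \eqref{par} and $\log\lambda\lesssim N$.
\end{proof}

Call a weight $W(t,x)\ge0$ \emph{temperate} if $W(t,x)\le C\ag{(x-x')/\ell}^CW(t,x')$ for a constant $C$ independent of $\lambda$ and $T$. The weight $Q$ is temperate, and so is
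\[
\fm=N(1+Q)+\kappa Q+\kappa^2 .
\]

\subsection{Rays and the curvature decomposition}
A point $\Gamma=(y,z,q)$ represents the line element of slope $q$ at $(y,z)$. Its unit tangent is $e=(1,q)/\ag q$ and its unit normal is $n=(-q,1)/\ag q$. We only use $|q|\le3$. Put
\begin{gather*}
\cH=V^z-qV^y+\bar c\ag q,\qquad D=\partial_y+q\partial_z,\\
X=\partial_t-\cH_q\partial_y+(\cH-q\cH_q)\partial_z+(D\cH)\partial_q .
\end{gather*}
A \emph{ray} is an integral curve $\Gamma(t)$ of $X$ on $[0,T]$ with $|q(0)|\le1$. Its spatial velocity is $V+\bar cn$. We measure sets of rays by the Lebesgue measure $d\Gamma$ of their initial points.

Both $D\cH$ and the divergence $2\cH_z$ of $X$ are $O(\kappa)$. Hence, if $T_0$ is small, $|q(t)-q(0)|\le\frac14$, and $d\Gamma$ is comparable to Lebesgue measure at every time. Moreover, along a ray,
\begin{equation}\label{adot}
\frac{da}{dt}=(V-\bv+\bar cn)\cdot\nabla a\simeq1 .
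\end{equation}

With $V_e=V\cdot e$ and $V_n=V\cdot n$, define
\[
F=\frac{\ag q^3}{\bar c}\Big(\partial_eV_e-(1+\gamma_0)(\dv V+\partial_n\bar h)\Big),\qquad Z=D+F\partial_q .
\]
Here $e$ and $n$ are constant in $x$. The next lemma is our form of the curvature decomposition in \cite{KR,ST}.

\begin{Lemma}\label{curv}
The function $\mathcal R=ZD\cH-XF+FZ\cH_q$ satisfies $|\mathcal R|\lesssim N\fm$.
\end{Lemma}
\begin{proof}
Let $\bar\bT=\partial_t+\bar\bv\cdot\nabla$, and let $\equiv$ denote equality up to $O(N\kappa^2)$. By $\bT\omega=O(\kappa^2)$, Lemma \ref{com}(1) and \eqref{trunc}, each of the $O(\log\lambda)$ dyadic pieces of $\bar\bT\nabla B$ is $O(\kappa^2)$. Differentiate \eqref{sym}, apply $S$, and use the same two estimates. This gives
\[
\bar\bT\partial_i\bar h+\bar c\,\partial_i\dv V\equiv0,\qquad\bar\bT\partial_iV+\bar c\,\nabla\partial_i\bar h\equiv0 .
\]
With $L=\bar\bT+\bar c\,\partial_n$, it follows that
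\[
L(\dv V+\partial_n\bar h)\equiv-\bar c\,\partial_e^2\bar h,\qquad L\partial_eV_e\equiv-\bar c\,\partial_e^2\bar h+\bar c\,\partial_e\partial_nV_e .
\]
Now $\partial_nV_e=\partial_eV_n\pm\curl V$, $L\bar c=O(\kappa)$ and $D^2\cH=\ag q^3\partial_e^2(V_n+\gamma_0\bar h)$. Therefore
\[
LF\equiv D^2\cH+O(|\nabla\curl V|).
\]
Finally, $XF=LF-B\cdot\nabla F+O(\kappa^2)$, $|\nabla F|\lesssim\lambda\kappa$, and $\mathcal R=D^2\cH-XF+O(\kappa^2)$. The claim follows from Lemma \ref{weight}.
\end{proof}

\subsection{Approximate wave fronts}
Fix $t$. The \emph{front} of $\Gamma=(y_0,z_0,q_0)$, $|q_0|\le2$, is the graph $z=\phi(y)$ of the solution of
\[
\phi''=F(t,y,\phi,\phi'),\qquad\phi(y_0)=z_0,\quad\phi'(y_0)=q_0 .
\]
We consider it on $|y-y_0|\le C\ell$, for a large fixed $C$. Along a front, $Z$ is the total derivative in $y$.

By \eqref{coef}, $|F|+|F_q|\lesssim\min\{\kappa,\lambda^{1/4}\}$, so $\phi'=q_0+o(1)$. Also, along the front,
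\begin{equation}\label{Fz}
\|F_z\|_{L^2_y}\lesssim\lambda^{\frac34},\qquad\int(\ell|F_z|+|F_q|)\,dy=o(1).
\end{equation}
These bounds hold at every time, however large $\kappa(t)$ is. We record three consequences for the linearized equation $\psi''=F_z\psi+F_q\psi'+g$.
\begin{enumerate}
\item[(a)] If $g=0$, $\psi(y_0)=0$ and $\psi'(y_0)=1$, then $\psi'=1+o(1)$.
\item[(b)] If $\psi(y_0)=\psi'(y_0)=0$, then $|\psi|+\ell|\psi'|\lesssim\ell^2\sup|g|$.
\item[(c)] Sliding a line element along its front by a fixed amount $O(\ell)$ in $y$ is an injective map with Jacobian $\exp\int F_q\,dy=1+o(1)$.
\end{enumerate}

\begin{Lemma}\label{eik}
Let $\Gamma(t)$ be a ray, and let $\phi(t,\cdot)$ be its front at time $t$.
\begin{enumerate}
\item The error $E=\phi_t-\cH(t,y,\phi,\phi')$ satisfies $\lambda|E|+\lambda\ell|E'|\lesssim\fm$, with $\fm$ evaluated on the ray.
\item A variation of rays which has the form $\delta_1Z+\delta_2\partial_q$ at one time has this form at all times, and
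\begin{equation}\label{Jac}
\dot\delta_1=O(\kappa)\delta_1-\cH_{qq}\delta_2,\qquad\dot\delta_2=\mathcal R\delta_1+O(\kappa)\delta_2,\qquad\cH_{qq}\simeq1 .
\end{equation}
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Differentiating $\phi(t,y(t))=z(t)$ and $\phi'(t,y(t))=q(t)$ gives $E=E'=0$ at $y(t)$. Differentiating the equation of the front in $t$ gives
\[
E''=F_t+F_z(E+\cH)+F_q(E'+Z\cH)-Z^2\cH .
\]
Since $Z\cH=D\cH+F\cH_q$, we have
\[
F_t+\cH F_z+(Z\cH)F_q=XF+\cH_qZF,\qquad Z^2\cH=ZD\cH+\cH_qZF+FZ\cH_q .
\]
Thus $E''=F_zE+F_qE'-\mathcal R$. Now use (b), Lemma \ref{curv} and $\lambda\ell^2N=1$.

(2) For any variation, $\frac d{dt}(\delta z-q\,\delta y)=\cH_z(\delta z-q\,\delta y)$, which proves the first claim. We have $\delta_1=\delta y$ and $\delta_2=\delta q-F\delta y$. Linearizing $\dot y=-\cH_q$ and $\dot q=D\cH$ gives
\[
\dot\delta_1=-(Z\cH_q)\delta_1-\cH_{qq}\delta_2,\qquad\dot\delta_2=\mathcal R\delta_1+(\partial_qD\cH+F\cH_{qq})\delta_2 .\qedhere
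\]
\end{proof}

\subsection{Slabs and overlap estimates}
Our slabs lie between level sets of
\[
\Lambda(t,x)=Nt+N\int_{-\infty}^{a(t,x)}\frac{Q^2}{1+Q}\,da' .
\]
By Lemma \ref{weight} and \eqref{adot},
\begin{equation}\label{Lam}
\begin{gathered}
0\le\Lambda\lesssim N_0,\qquad|\Lambda(t,x)-\Lambda(t,x')|\lesssim N_0|x-x'|^{\frac12},\\
\frac{d\Lambda}{dt}\simeq N(1+Q)\quad\text{along rays}.
\end{gathered}
\end{equation}
By \eqref{par}, $\Lambda$ changes by $o(1)$ over distances $O(\ell)$.

For $x=(y,z)$, let $\Gamma_{t,y}(z',q,Y)$ be the line element obtained by sliding $(y,z',q)$ along its front at time $t$ to the abscissa $y+\ell Y$. Let $\cB(t,x)$ be the set of rays which at time $t$ pass through $\Gamma_{t,y}(z',q,Y)$ for some
\[
|z'-z|\le\lambda^{-1},\qquad|q|\le\tfrac12,\qquad|Y|\le1 .
\]
By (c), $d\Gamma\simeq\ell\,dz'\,dq\,dY$ on this set. The following is the analogue of the overlap estimate in \cite{ST}.

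\begin{Lemma}\label{over}
There is $\epsilon_0\in(0,\frac12)$ such that $|\Lambda(t_1,x_1)-\Lambda(t_2,x_2)|\le\epsilon_0$ implies
\[
|\cB(t_1,x_1)\cap\cB(t_2,x_2)|\lesssim\ell\lambda^{-\frac32}|t_1-t_2|^{-\frac12}.
\]
\end{Lemma}
\begin{proof}
Write $x_i=(y_i,z_i)$. We may assume that $\Delta=t_2-t_1>0$ and that the intersection contains a ray. Along this ray $\Lambda$ grows by at most $2\epsilon_0$ on $[t_1,t_2]$. Hence $N\Delta\le2\epsilon_0$, and the interval $I$ covered by $a$ satisfies $|I|\simeq\Delta$ and $N\int_IQ\lesssim1$.

Consider any ray which is within $O(\ell)$ of $x_1$ at time $t_1$. It covers an interval $I'$ of length $\simeq|I|$, whose left endpoint is within $O(\ell)$ of that of $I$. Shifts by $O(\ell)$ change $Q$ by bounded factors, and $\mathsf MQ\lesssim Q$ makes $Q\,da$ a doubling measure. So $\int_{I'}Q\lesssim\int_IQ$. Using also $\int(Q^2+\kappa^2)\,dt\lesssim1$, we find on all these rays
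\[
\int_{t_1}^{t_2}|\mathcal R|\,dt\lesssim N\int_{t_1}^{t_2}\fm\,dt\lesssim N,
\]
with a constant independent of $\epsilon_0$. If $\epsilon_0$ and $T_0$ are small, integration of \eqref{Jac} gives, at time $t_2$,
\begin{align}
|\delta_1|\lesssim1,\quad|\delta_2|\lesssim N\qquad&\text{if }(\delta_1,\delta_2)(t_1)=(1,0),\label{J1}\\
-\delta_1\simeq\Delta,\quad\delta_2\simeq1\qquad&\text{if }(\delta_1,\delta_2)(t_1)=(0,1).\label{J2}
\end{align}

For such a ray let $\mathsf y$ be its abscissa at time $t_2$. When $|\mathsf y-y_2|\lesssim\ell$, let $\Psi$ be the height at $y_2$ of its front at time $t_2$. Sliding does not change a front. So, by (a), a variation $\delta_1Z+\delta_2\partial_q$ at time $t_2$ changes $\Psi$ at the rate
\begin{equation}\label{dPsi}
(1+o(1))(y_2-\mathsf y)\,\delta_2 .
\end{equation}

Fix $z'$ and $Y$, and suppose that the ray through $\Gamma_{t_1,y_1}(z',q,Y)$ belongs to $\cB(t_2,x_2)$. Then $|\mathsf y-y_2|\le\ell$ and $|\Psi-z_2|\le\lambda^{-1}$. Move $Y$ to $0$. By \eqref{J1} and \eqref{dPsi}, $\mathsf y$ changes by $O(\ell)$ and $\Psi$ changes by $O(N\ell^2)=O(\lambda^{-1})$. Thus the ray through $(y_1,z',q)$ satisfies
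\[
|\mathsf y(q)-y_2|\lesssim\ell,\qquad|\Psi(q)-z_2|\lesssim\lambda^{-1}.
\]
By \eqref{J2}, $-\mathsf y'(q)\simeq\Delta$, so the first condition defines an interval. Let $q_*$ minimize $|\mathsf y-y_2|$ on it. By \eqref{J2} and \eqref{dPsi}, $\Psi$ is monotone on each side of $q_*$, with $|\Psi'(q)|\gtrsim\Delta|q-q_*|$. The second condition therefore confines $q$ to a set of measure $O((\lambda\Delta)^{-1/2})$. Integrate in $z'$ and $Y$.
\end{proof}

\section{Proof of Proposition \ref{Str}}
We follow the restrictions of $u$ to the fronts of the rays, and then recover $u$ from them.

\subsection{Local energy estimate}
For $j\in\R$, consider the temperate weights
\[
W_j'=\ag{\Lambda-j}^{-2}N(1+Q)+Q^2,\qquad W_j=W_j'+\kappa^4 .
\]
\begin{Lemma}\label{LE}
If $\epsilon_1$ is small, then $\int_0^T\!\int W_j|u|^2dx\,dt\lesssim1$, uniformly in $j$.
\end{Lemma}
\begin{proof}
The term $\kappa^4$ is controlled by hypothesis. The function $\Theta=\arctan(\Lambda-j)+\int_{-\infty}^aQ^2$ is bounded and satisfies
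\[
(\partial_t+\bar\bv\cdot\nabla+\bar c\,\partial_z)\Theta\gtrsim W_j',\qquad|\nabla\Theta|\lesssim W_j' .
\]
Write $i|\nabla|u=\partial_zu+i\mathsf ku$, where the real symbol of $\mathsf k$ is $|\xi|-\zeta$, cut off smoothly to $\zeta\simeq\lambda$, $|\eta|\lesssim\epsilon_1\lambda$. This symbol has the form $\epsilon_1^2\lambda\,m(\eta/\epsilon_1\lambda,\zeta/\lambda)$ with $m$ bounded in $C_c^\infty$. So for large $\lambda$ its kernel $k$ satisfies $\int|x|\ag{x/\ell}^C|k(x)|\,dx\lesssim\epsilon_1$. Since $W_j'$ is temperate,
\[
|\ag{[\mathsf k,\bar c\,\Theta]u,u}|\lesssim\epsilon_1\int W_j'|u|^2dx+\kappa .
\]
Equation \eqref{half} now gives
\[
\frac d{dt}\int\Theta|u|^2dx\ge(C^{-1}-C\epsilon_1)\int W_j'|u|^2dx-C\kappa,
\]
with $C$ independent of $\epsilon_1$. Choose $\epsilon_1$ small and integrate.
\end{proof}
From now on $\epsilon_1\le\frac1{100}$ is fixed.

\subsection{Superpositions of fronts}
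Fix $t$. For $\Gamma=(y_0,z_0,q_0)$ with front $\phi$, let
\[
\cM g(\Gamma)=\sup\Big|\int\alpha(Y)\,g\big(y_0+\ell Y,\phi(y_0+\ell Y)\big)\,dY\Big|,
\]
the supremum being taken over the unit ball of $H^1_0(-3,3)$.

\begin{Lemma}\label{Bes}
If $g$ has spectrum in $\{\zeta\simeq\lambda\}$ and $W$ is temperate, then
\[
\int_{|q_0|\le2}W(t,y_0,z_0)\,(\cM g)^2\,dy_0\,dz_0\,dq_0\lesssim\frac{1+\kappa(t)/N}{\lambda\ell}\int W|g|^2dx .
\]
\end{Lemma}
\begin{proof}
Let $\chi\in C_c^\infty(\R)$ equal one on $[-1,1]$. For straight segments of length $r$, put
\[
\cM_rg(y,z,q)=\|\chi(Y)g(y+rY,z+qrY)\|_{H^{-1}_Y}.
\]
By Plancherel's theorem in $(y,z)$,
\begin{equation}\label{flat}
\begin{split}
\int_{\R^3}(\cM_rg)^2&\simeq\iiint|\hat g(\xi)|^2\ag k^{-2}\big|\hat\chi(k-r(\eta+q\zeta))\big|^2dq\,dk\,d\xi\\
&\lesssim(\lambda r)^{-1}\|g\|_{L^2}^2 .
\end{split}
\end{equation}

Suppose first that $W=1$. Take $K=\lceil(1+\kappa/N)^{1/2}\rceil$ and $r=\ell/K$, so that $\lambda r^2\kappa\le1$. By a partition of unity, split the integral defining $\cM g$ into $O(K)$ pieces, supported in $|y-y_i|\le r$, where $y_i=y_0+ir$. Let $(y_i,z_i,q_i)$ be the line element of the front at $y_i$, and let $z=\phi_i(y)$ be the tangent line there. In the variable $(y-y_i)/r$, the function $\lambda(\phi-\phi_i)$ is bounded in $C^1$, and the amplitude of the piece is bounded in $H^1$.

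Since $g$ is band-limited in $z$, there is a Schwartz function $\varphi$ such that
\[
g(y,\phi(y))=\int\varphi\big(\lambda(\phi-\phi_i)(y)-\tau\big)\,g\big(y,\phi_i(y)+\tau/\lambda\big)\,d\tau .
\]
Absorbing the factor $\varphi$ into the amplitude, we obtain
\[
\cM g(\Gamma)\lesssim\frac1K\sum_{|i|\le3K}\int\ag\tau^{-2}\cM_rg(y_i,z_i+\tau/\lambda,q_i)\,d\tau .
\]
By (c) and \eqref{flat}, $\|\cM g\|_{L^2}^2\lesssim K(\lambda\ell)^{-1}\|g\|_{L^2}^2$. This proves the case $W=1$.

In general, tile the plane by squares of side $\ell$ with centers $x_k$. Let $\varphi_k(x)=\varphi_0((x-x_k)/\ell)$, where $\varphi_0$ is a Schwartz function with compact spectrum and $|\varphi_0|\ge1$ on a large disc. On the $k$-th square, $\cM g\lesssim\cM(\varphi_kg)$, because $1/\varphi_k$ can be absorbed into $\alpha$. Apply the unweighted estimate to $\varphi_kg$, multiply by $W(t,x_k)$, and sum.
\end{proof}

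\subsection{Propagation along the rays}
Fix $\chi\in C_c^\infty(-3,3)$ equal to one on $[-2,2]$. For a ray $\Gamma$ with abscissa $y(t)$ and front $\phi$, define
\begin{gather*}
G(t,Y)=\chi(Y)\,u\big(t,y(t)+\ell Y,\phi(t,y(t)+\ell Y)\big),\\
b(t,\Gamma)=\|G(t)\|_{H^{-2}(\R)},\qquad b_j(\Gamma)=\sup_{0\le t\le T}\ag{\Lambda-j}^{-1}b(t,\Gamma),
\end{gather*}
where $\Lambda$ is evaluated on the ray.

\begin{Lemma}\label{prop}
Uniformly in $j$, we have $\int b_j^2\,d\Gamma\lesssim(\lambda\ell)^{-1}$.
\end{Lemma}
\begin{proof}
\textbf{Step 1. The equation for $G$.} Let $\mathsf m_q$ denote any multiplier whose symbol is a fixed $C_c^\infty$ function of $(q,\xi/\lambda)$. Taylor's formula for $|\xi|=\zeta\ag{\eta/\zeta}$ at $\eta/\zeta=-q$ gives
\[
i|\nabla|u=\ag qu_z-\frac q{\ag q}Du+\lambda^{-1}D^2u^\sharp,\qquad u^\sharp=\mathsf m_qu .
\]
Take $q=\phi'$. Using \eqref{half} and $\dot y=-\cH_q|_{\Gamma(t)}$, we find
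\begin{equation}\label{Gt}
\partial_tG=\chi\Big\{Eu_z+\big(\cH_q-\cH_q|_{\Gamma(t)}\big)Du-\lambda^{-1}\bar c\,D^2u^\sharp-B\cdot\nabla u+f\Big\}.
\end{equation}
Test this against a function in the unit ball of $H^3(\R)$, and let $\alpha$ be the product of that function with $\chi$. On the front, $Z=\ell^{-1}\partial_Y$ and $D=Z-F\partial_q$. Integration by parts gives
\[
\int\alpha\big(\cH_q-\cH_q|_{\Gamma(t)}\big)Du=-\int\Big\{(Z\alpha)\big(\cH_q-\cH_q|_{\Gamma(t)}\big)+\alpha Z\cH_q\Big\}u
\]
and
\begin{multline*}
\int\alpha\bar c\,D^2u^\sharp=\int(Z^2\alpha)\bar c\,u^\sharp+\int(Z\alpha)\big\{(D\bar c)u^\sharp+\bar cF\partial_qu^\sharp\big\}\\
-\int\alpha\big\{(D\bar c)Du^\sharp+\bar cF\partial_qDu^\sharp\big\}.
\end{multline*}

\textbf{Step 2. The error terms.} The following factors are bounded together with their $Y$-derivatives, and so can be absorbed into an $H^1_0$ amplitude:
\begin{itemize}
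\item smooth functions of $\bar c$ and $\phi'$, since $\ell\lambda^{1/4}\le1$;
\item $\lambda E/\fm$, by Lemma \ref{eik}(1);
\item $(\cH_q-\cH_q|_{\Gamma(t)})/(\ell\kappa)$, since $Z\cH_q=O(\kappa)$.
\end{itemize}
Each of $F$, $D\bar c$ and $Z\cH_q$ is a finite sum of factors of the first kind times components of $\nabla V$ or $\nabla\bar h$. Also $\lambda^{-1}\ell^{-2}=N\le\fm$ and $\lambda^{-1}\ell^{-1}\le1$. Therefore every term coming from \eqref{Gt}, apart from $f$, has the form
\[
\int\alpha_1\,g\,(\mathsf m_qu)|_{q=\phi'}\,dY,\qquad\|\alpha_1\|_{H^1_0(-3,3)}\lesssim1 .
\]
Here $g$ is either the value of $\fm$ on the ray, or a component of $\nabla V$, $\nabla\bar h$ or $\lambda B$. In the second case $g$ is a function of $(t,x)$ which does not depend on the ray, has spectrum in $|\xi|\le\lambda/100$, and satisfies $|g|\lesssim\fm$.

Expand $\mathsf m_q$ in a Fourier series in $q$. The coefficients are multipliers with rapidly decreasing bounds, while the $k$-th exponential, evaluated at $\phi'$, costs $O(\ag k)$ in $\alpha_1$. These multipliers are bounded on $L^2(W)$ for temperate $W$, and their products with $g$ have spectrum in $\{\zeta\simeq\lambda\}$. Let $\mathcal N$ be the sum of $\cM u$ and of the resulting terms $\cM(\mathsf mu)$ and $\fm^{-1}\cM(g\,\mathsf mu)$. Then
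\[
\|G\|_{H^{-1}}\lesssim\cM u\le\mathcal N,\qquad\|\partial_tG\|_{H^{-3}}\lesssim\fm\,\mathcal N+\cM f .
\]
Lemma \ref{Bes}, applied with the weights $W$ and $W\fm^{-2}$, gives for every temperate $W$
\begin{equation}\label{NB}
\int W\mathcal N^2d\Gamma\lesssim\frac{1+\kappa/N}{\lambda\ell}\int W|u|^2dx .
\end{equation}

\textbf{Step 3. Integration in time.} We have $|\partial_tb^2|\lesssim\|G\|_{H^{-1}}\|\partial_tG\|_{H^{-3}}$, and $d\Lambda/dt\lesssim\fm$ on the ray. Choose $t_0$ with $\kappa(t_0)\le T^{-1/4}\le N$. Then
\[
b_j^2\lesssim(\cM u)^2|_{t=t_0}+\int_0^T\Big(\ag{\Lambda-j}^{-2}\fm\,\mathcal N^2+\cM u\,\cM f\Big)dt .
\]
Integrate over the rays. By \eqref{half}, $f$ also has spectrum in $\{\zeta\simeq\lambda\}$. So, by Lemma \ref{Bes}, the first and last terms contribute at most
\[
C(\lambda\ell)^{-1}\Big(1+\int_0^T\kappa^2dt\Big).
\]
For the middle term, $\kappa^2Q\le Q^2+\kappa^4$ implies
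\[
\ag{\Lambda-j}^{-2}\fm\,(1+\kappa/N)\lesssim W_j .
\]
Now apply \eqref{NB} and Lemma \ref{LE}.
\end{proof}

\subsection{Recovering the solution}
\begin{Lemma}\label{inv}
There is a measurable function $x(t)$ such that
\[
\|u(t)\|_{L^\infty}\lesssim\lambda^{\frac34}+\lambda^2\int_{\cB(t,x(t))}b(t,\Gamma)\,d\Gamma .
\]
\end{Lemma}
\begin{proof}
Fix $t$ and put $\tilde u=\lambda\partial_z^{-1}u$. Then $\|\tilde u\|_{L^\infty}\simeq\|u\|_{L^\infty}\lesssim\lambda$. We estimate $\tilde u$ at an arbitrary point, which we take to be the origin. Let $\phi(y;q)$ be the front of $(0,0,q)$, and let $\psi=\partial_q\phi$. Let $\chi_0\in C_c^\infty(-1,1)$ be even and equal to one near $0$. Integration in $q$ gives the identity
\begin{equation}\label{ident}
\lambda\int_{-1/2}^{1/2}\!\int\chi_0(y/\ell)\,\frac\psi y\,u(y,\phi)\,dy\,dq=I_+-I_-,
\end{equation}
where
\[
I_\pm=\mathrm{p.v.}\int\frac{\chi_0(y/\ell)}y\,\tilde u\big(y,\phi(y;\pm\tfrac12)\big)\,dy .
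\]

\textbf{Step 1. We claim that $I_\pm=\pm i\pi\tilde u(0)+O(\lambda^{3/4})$.} Let $r=\lambda^{-3/4}$, and split $I_\pm$ by means of $\chi_0(y/r)$.

In the inner part, replace the front by its tangent line. This costs
\[
O(\lambda^{\frac54}r^2\|\tilde u\|_{L^\infty})=O(\lambda^{\frac34}).
\]
On the tangent line, $\tilde u$ has frequencies $\eta\pm\zeta/2$, which have size $\lambda$ and sign $\pm$. Since $\lambda r=\lambda^{1/4}$, the integral over the line is $\pm i\pi\tilde u(0)+O(1)$.

In the outer part, write $\tilde u=(Z-F\partial_q)D^{-1}\tilde u$. For $q$ near $\pm\frac12$, both $D^{-1}\tilde u$ and $\partial_qD^{-1}\tilde u$ are $O(\lambda^{-1}\|\tilde u\|_{L^\infty})=O(1)$. One integration by parts bounds this part by $C(r^{-1}+\lambda^{1/4}\log\lambda)$. The claim follows.

\textbf{Step 2. The amplitude $\psi/y$.} By (a), $\psi/y\simeq1$. The linearized equation gives $\psi/y=J_1+J_2$, where, with $g=F_z\psi/y$,
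\[
J_1=1+\int_0^y\Big(1-\frac{y'}y\Big)y'g(y')\,dy',\qquad J_2=\int_0^y\Big(1-\frac{y'}y\Big)F_q\psi'\,dy' .
\]
We have $|J_2|\lesssim\lambda^{1/4}|y|$. The change of variables $q\mapsto z=\phi(y;q)$ has $dz\simeq|y|\,dq$. So $J_2$ contributes to \eqref{ident} at most
\[
C\lambda^{\frac54}\int_{|x|\lesssim\ell}|u|\,dx\lesssim\lambda^{\frac54}\ell\le\lambda^{\frac34}.
\]
Next, $J_1(0)=1$, $J_1'(0)=0$ and $J_1''=g-2y^{-3}\int_0^yy'^2g\,dy'$. Hardy's inequality and \eqref{Fz} give $\|J_1''\|_{L^2}\lesssim\lambda^{3/4}$. By \eqref{par}, $J_1(\ell\,\cdot)$ is bounded in $H^2(-1,1)$.

For $|Y|\le1$, the element $\Gamma_{t,0}(0,q,Y)$ has the same front as $(0,0,q)$, and its cutoff $\chi$ equals one for $|y|\le\ell$. Hence
\[
|\tilde u(0)|\lesssim\lambda^{\frac34}+\lambda\ell\int_{-1/2}^{1/2}b\big(t,\Gamma_{t,0}(0,q,Y)\big)\,dq,\qquad|Y|\le1 .
\]

\textbf{Step 3. Averaging.} Choose $x(t)$ measurably so that $|\tilde u(t,x(t))|\ge\frac12\|\tilde u(t)\|_{L^\infty}$. By Bernstein's inequality, $|\tilde u|\gtrsim\|\tilde u\|_{L^\infty}$ on a vertical segment through $x(t)$ of length $\simeq\lambda^{-1}$. Average the last estimate over this segment and over $Y$, and use $d\Gamma\simeq\ell\,dz'\,dq\,dY$.
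\end{proof}

\subsection{The proof of Proposition \ref{Str}}
For $j\in\epsilon_0\mathbb Z$, let
\[
\mathcal T_j=\{t\in[0,T]:\ j\le\Lambda(t,x(t))<j+\epsilon_0\}.
\]
By \eqref{Lam}, only $O(N_0)$ of these sets are nonempty. Write $\cB_t=\cB(t,x(t))$. If $t\in\mathcal T_j$ and $\Gamma\in\cB_t$, then $b(t,\Gamma)\lesssim b_j(\Gamma)$.

By Lemma \ref{over} and the Hardy-Littlewood-Sobolev inequality,
\[
\Big\|\int_{\mathcal T_j}g(t)\mathbf 1_{\cB_t}\,dt\Big\|_{L^2(d\Gamma)}^2\lesssim\ell\lambda^{-\frac32}\iint\frac{|g(t)||g(t')|}{|t-t'|^{1/2}}\,dt\,dt'\lesssim\ell\lambda^{-\frac32}\|g\|_{L^{4/3}}^2 .
\]
By duality and Lemma \ref{prop},
\[
\lambda^2\Big\|\int_{\cB_t}b_j\,d\Gamma\Big\|_{L^4(\mathcal T_j)}\lesssim\lambda^2\big(\ell\lambda^{-\frac32}\big)^{\frac12}(\lambda\ell)^{-\frac12}=\lambda^{\frac34}.
\]
Sum the fourth powers over $j$ and use Lemma \ref{inv}. We get
\[
\|u\|_{L^4_tL^\infty_x}\lesssim N_0^{\frac14}\lambda^{\frac34}=\lambda^{\frac12+\frac1{3+\beta}}.
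\]
This proves Proposition \ref{Str}, and with it Theorem \ref{A}.\qed

\section{Proof of Theorem \ref{B}}
The auxiliary notation of Sections 4 and 5 is no longer in force. We write $B_R$ for the disc of radius $R$ about the origin.

\subsection{A reduction to compactly supported data}
\begin{proposition}\label{infl}
Let $s,\sigma$ be as in Theorem \ref{B}. For every $n\ge1$ there is $\bU_{0,n}\in C_c^\infty(B_4)$ with
\[
\|\bU_{0,n}\|_{H^s}+\|\curl\bv_{0,n}\|_{H^\sigma}\le2^{-n}
\]
and the following property. No solution of \eqref{sym} on $[0,1/n]$ whose data agree with $\bU_{0,n}$ on $B_6$ satisfies
\begin{equation}\label{false}
\|\bU\|_{L^\infty_tH^s_x}+\|\rho\|_{L^\infty_{t,x}}\le n .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{B} from Proposition \ref{infl}]
As in \cite{L,ACY}, we add up a sequence of data. Let
\[
\bU_0=\sum_{n\ge n_0}\bU_{0,n}(x_1-20n,x_2).
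\]
For large $n_0$ these data satisfy \eqref{data}, by \eqref{prod}. A solution in $L^\infty([0,T],H^s)$ would satisfy \eqref{false} on $[0,1/n]$ for all large $n$. After a translation, this contradicts the proposition.
\end{proof}

It remains to prove Proposition \ref{infl}. Fix $n$. Let $C_n$ be the constant of Lemma \ref{rel} for solutions with \eqref{false}. Let $\gamma_1=1+\gamma_0$. Fix an even function $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. The parameters will be chosen in the order
\[
\eta_n,\quad(\tau_1,k_0),\quad\epsilon,\quad\delta,\quad b,\quad A,\quad\lambda .
\]
The letter $C$ denotes constants independent of all of them. The constants in $O(\cdot)$, $o(\cdot)$ and $\lesssim$ may depend on all of them except $\lambda$.

\subsection{The profile}
Let $f(\tau,\theta,Y)$ solve the Burgers equation
\[
\partial_\tau f+\gamma_1f\partial_\theta f=0,\qquad f(0)=\chi(\theta)\chi(Y).
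\]
It is smooth and compactly supported up to a finite time $\tau^*$. For $|Y|\le1$ it does not depend on $Y$, and its derivative blows up at $\tau^*$. Since $s>\frac32$ and the $L^2$ norm is conserved, $\||\partial_\theta|^sf(\tau)\|_{L^2}\to\infty$ as $\tau\to\tau^*$.

Let $\eta_n=2^{-n}/C$, with $C$ large. Let $k$ be dual to $\theta$, and put $\|g\|_*=\|\mathbf 1_{|k|\le k_0}|k|^s\hat g\|_{L^2}$. Choose $\tau_1<\tau^*$ and $k_0$ so that
\begin{equation}\label{big}
\eta_n\big(\|f(\tau_1)\|_*-3\big)>Cn .
\end{equation}
Let $f_\delta$ be obtained from $f$ by the multiplier $\chi(\delta k)-\chi(k/\delta)$. As $\delta\to0$, $f_\delta\to f$ in $C^1([0,\tau_1],H^m)$ for every $m$. In particular,
\[
L=1+\sup_{0<\delta\le1,\ \tau\le\tau_1}\|\partial_\theta f_\delta\|_{L^\infty}<\infty .
\]

Let $\mathcal O(\vartheta)$ be the solution group of
\[
\partial_\vartheta g+\tfrac12\partial_\theta^{-1}\partial_Y^2g+\tfrac12Y^2\partial_\theta g=0 .
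\]
At frequency $k$ this is a harmonic oscillator. The $m$-th Hermite function of $|k|^{1/2}Y$ is multiplied by $e^{-i\,\mathrm{sgn}(k)(m+\frac12)\vartheta}$. Thus $\mathcal O(\vartheta)$ is real, unitary and $4\pi$-periodic, and commutes with multipliers in $k$. It acts smoothly on Schwartz functions whose $k$-spectrum lies in a fixed compact subset of $\R\setminus\{0\}$.

Put $g(\vartheta,\tau)=\mathcal O(\vartheta)f_\delta(\tau)$ and
\[
e_1(\vartheta)=\sup_{\tau\le\tau_1}\|\partial_\theta g\|_{L^\infty},\qquad e_2(\vartheta)=\sup_{\tau\le\tau_1}\|\partial_\tau g+\gamma_1g\partial_\theta g\|_{L^2}.
\]
These functions are continuous and periodic. We have $e_1(0)<L$, and $e_2(0)\to0$ as $\delta\to0$.

Let $\epsilon>0$ be small, depending on $n,\tau_1,k_0$ and $L$. Choose $\delta$ so that $e_2(0)<\epsilon$ and $\|f_\delta(\tau_1)-f(\tau_1)\|_*\le1$. Then choose a smooth, positive, $4\pi$-periodic function $b(\vartheta)$, with $b^{3/2}$ concentrated near $4\pi\mathbb Z$, such that
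\begin{equation}\label{bch}
\int_0^{4\pi}b^{\frac32}d\vartheta=1,\qquad\int_0^{4\pi}e_1b^{\frac32}d\vartheta\le L,\qquad\int_0^{4\pi}e_2b^{\frac32}d\vartheta\le\epsilon .
\end{equation}
The function $b$ will be the width of the pulse. For $A\ge1$ and large $\lambda$, set
\[
\mu=(A/\eta_n)^2\lambda^{2s-3},\qquad\varepsilon=\mu/\lambda,\qquad N=\mu^2/\lambda,\qquad\mathfrak n=A\lambda^{-\frac32}\mu^{-\frac12}.
\]
Then $\lambda^s\mathfrak n=\eta_n$ and $\mu\lesssim\lambda^{4/7}$. We use the variables
\[
\theta=\lambda(x_1-t),\qquad Y=\mu x_2,\qquad\mathsf t=Nt .
\]
A function of the form $A\lambda^{-1}u(\theta,Y)$ has $L^2_x$ norm $\mathfrak n\|u\|_{L^2}$.

We first treat the case $s\ge\frac74$, in which $\sigma<\frac32$ and $N\ge A$. Define $\vartheta(\mathsf t)$ by $d\mathsf t=b^2d\vartheta$ and $\vartheta(0)=0$. Dots denote derivatives in $\mathsf t$. Put
\[
K(\mathsf t)=\frac{b^{-3}-\ddot b}b,\qquad\mathcal Lg(\theta,Y)=b^{-\frac12}g\Big(\theta+\frac{\dot b}{2b}Y^2,\frac Yb\Big).
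\]
The function $K$ is smooth and periodic. The map $\mathcal L$ is unitary and commutes with multipliers in $k$; it is the classical lens transform, see \cite{Ni}. Define $\tau(t)$ by
\[
d\tau=Ab^{-\frac12}dt=AN^{-1}b^{\frac32}d\vartheta,\qquad\tau(0)=0,
\]
and let $u=\mathcal Lg(\vartheta,\tau)$. Direct differentiation gives the following identity for the Khokhlov-Zabolotskaya operator \cite{ZK}:
\begin{multline}\label{KZ}
\partial_tu+\tfrac N2\big(\partial_\theta^{-1}\partial_Y^2u+KY^2\partial_\theta u\big)+A\gamma_1u\partial_\theta u\\
=\frac{d\tau}{dt}\,\mathcal L\big(\partial_\tau g+\gamma_1g\partial_\theta g\big).
\end{multline}
Here $\partial_t$ is taken at fixed $(\theta,Y)$.

Let $t_1$ be the time at which $\tau=\tau_1$. Each period of $\vartheta$ increases $\tau$ by $A/N\le1$. By \eqref{bch},
\begin{equation}\label{ave}
\int_0^{\tau_1}e_1\,d\tau\le(\tau_1+1)L,\qquad\int_0^{\tau_1}e_2\,d\tau\le(\tau_1+1)\epsilon,
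\end{equation}
and $t_1\le(\tau_1+1)A^{-1}\int_0^{4\pi}b^2d\vartheta$. Fix $A$ so large that $t_1\le\min\{\frac12,\frac1n,C_n^{-1}\}$. For $t\le t_1$, the functions $u$ and $N^{-1}\partial_tu$ stay in a bounded set of Schwartz functions, independent of $\lambda$, with $k$-spectrum in a fixed compact set away from $0$.

\subsection{The shear layer}
Let $R$ be a sufficiently small positive power of $\lambda$. Define
\[
\bv_0^b=-\nabla^\perp\Big(\tfrac16\varepsilon^2\mu^{-1}K(Nx_1)\,Y^3\chi(x_1)\chi(Y/R)\Big).
\]
For $|x_1|\le1$ and $|Y|\le R$, its first component is $\frac12\varepsilon^2K(Nx_1)Y^2$. Its second component is $O(R^3\varepsilon^3)$, since $N=\varepsilon\mu$. Moreover,
\[
\|\bv_0^b\|_{H^m}\lesssim R^4\varepsilon^2\mu^{m-\frac12},\qquad\|\bv_0^b\cdot\nabla\bv_0^b\|_{L^2}\lesssim R^7\varepsilon^4N\mu^{-\frac12}.
\]
The hypothesis $s<s_*(\sigma)$ means that $(2s-3)(\sigma+\frac52)<2$. Therefore
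\begin{equation}\label{small}
\|\bv_0^b\|_{H^{\sigma+1}}\lesssim R^4\mu^{\sigma+\frac52}\lambda^{-2}=o(1).
\end{equation}

Since $\sigma+1>2$, the classical theory \cite{M} gives a smooth solution $\bU^b$ of \eqref{sym} on $[0,1]$ with data $(0,\bv_0^b)$. It satisfies $\|\bU^b\|_{H^m}\lesssim\|\bv_0^b\|_{H^m}$ for all $m\ge0$, and it is supported in $B_4$ for $t\le\frac12$.

The stationary function $(0,\bv^b_0)$ solves \eqref{sym} with right-hand side $(0,\bv_0^b\cdot\nabla\bv_0^b)$. Apply Lemma \ref{rel}, and interpolate the resulting $L^2$ bound with the $H^m$ bound. For $m$ large,
\[
\|\bU^b(t)-\bU^b(0)\|_{L^\infty}\lesssim R^7\varepsilon^4N\mu^{\frac12}\lambda^{\frac1m}\lesssim R^7\lambda^{-\frac97+\frac1m}.
\]
Together with \eqref{small}, this gives
\begin{equation}\label{bg}
\lambda\|\bU^b(t)-\bU^b(0)\|_{L^\infty}+\|\nabla\bU^b\|_{L^\infty}+\|\bU^b\|_{H^s}=o(1).
\end{equation}

\subsection{The approximate solution}
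With components ordered as $(h,v^1,v^2)$, define
\[
\bU^p=\frac A\lambda\Big(u+\tfrac12\varepsilon^2\partial_\theta^{-2}\partial_Y^2u,\ \ u,\ \ \varepsilon\,\partial_\theta^{-1}\partial_Yu\Big),\qquad\bU^a=\bU^b+\chi(|x|)\bU^p,
\]
and let $\bU_{0,n}=\bU^a(0)$. The cutoff $\chi(|x|)$ changes $\bU^p$ by $O(\lambda^{-\infty})$ in every Sobolev norm. The velocity in $\bU^p$ is a gradient. Hence $\|\curl\bv_{0,n}\|_{H^\sigma}=o(1)$ by \eqref{small}. Also,
\[
\|\bU_{0,n}\|_{H^s}\le C\eta_n\||\partial_\theta|^sf(0)\|_{L^2}+o(1).
\]
So the data have the size required in Proposition \ref{infl}.

Now insert $\bU^a$ into \eqref{sym}. In the variables $(t,\theta,Y)$, the derivatives $\partial_t,\partial_1,\partial_2$ become $\partial_t-\lambda\partial_\theta$, $\lambda\partial_\theta$, $\lambda\varepsilon\partial_Y$. The terms of order $A$ and $A\varepsilon$ cancel, and the right-hand side is
\begin{equation}\label{res}
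\mathbf R=\frac A\lambda\Big\{(1,1,0)\Big[\partial_tu+\tfrac N2\big(\partial_\theta^{-1}\partial_Y^2u+KY^2\partial_\theta u\big)+A\gamma_1u\partial_\theta u\Big]+\mathbf R'\Big\}.
\end{equation}
The remainder $\mathbf R'$ consists of the following terms, with sizes measured in $L^2_{\theta,Y}$.
\begin{itemize}
\item The remaining linear terms, which are $O(N\varepsilon)$.
\item The remaining terms quadratic in $\bU^p$, which are $O(\varepsilon)$.
\item The remaining terms in $\bv_0^b\cdot\nabla\bU^p$, including the effect of replacing $K(Nx_1)=K(\mathsf t+\varepsilon^2\theta)$ by $K(\mathsf t)$. These are $O(R^3N\varepsilon)$.
\item Terms containing $\nabla\bU^b$ or $\bU^b-\bU^b(0)$, which are $o(1)$ by \eqref{bg}.
\item The contribution of $|Y|>R$ or $|x|>1$, which is $O(\lambda^{-\infty})$.
\end{itemize}
Since $N\varepsilon=\mu^3\lambda^{-2}\lesssim\lambda^{-2/7}$, we have $\|\mathbf R'\|_{L^2}=o(1)$ uniformly on $[0,t_1]$. By \eqref{KZ} and \eqref{ave},
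\begin{equation}\label{app}
\begin{split}
\int_0^{t_1}\|\mathbf R\|_{L^2_x}\,dt&\le C\mathfrak n\big((\tau_1+1)\epsilon+o(1)\big),\\
\int_0^{t_1}\|\nabla\bU^a\|_{L^\infty_x}\,dt&\le C(\tau_1+1)L+o(1).
\end{split}
\end{equation}
For the second bound we used $A\|\partial_\theta u\|_{L^\infty}\le e_1\,d\tau/dt$. Derivatives of $\bU^p$ in $x_2$ are $O(\varepsilon)$.

If $s<\frac74$, no shear layer is needed. Take $\bU^b=0$, $K=0$, $\tau=At$ and $u=f_\delta(\tau)$, with $A$ so large that $t_1=\tau_1/A$ obeys the same bound as before. Now $N=o(1)$, so the bracket in \eqref{res} equals $A(\partial_\tau f_\delta+\gamma_1f_\delta\partial_\theta f_\delta)+o(1)$, and $\mathbf R'=O(\varepsilon)$. Thus \eqref{app} and the bounds for the data hold again.

\subsection{The proof of Proposition \ref{infl}}
Suppose that a solution $\bU$ as in the proposition satisfies \eqref{false}. Since $C_nt_1\le1$, Lemma \ref{rel} and \eqref{app} give
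\[
\|(\bU-\bU^a)(t_1)\|_{L^2(B_5)}\le CC_n\,e^{CC_n(\tau_1+1)L}\,\mathfrak n\big((\tau_1+1)\epsilon+o(1)\big).
\]
The factor in front of $\mathfrak n\epsilon$ was fixed before $\epsilon$. So we can choose $\epsilon$, and finally $\lambda$, such that the right-hand side is at most $k_0^{-s}\mathfrak n$.

Let $\chi_1\in C_c^\infty(B_5)$ satisfy $0\le\chi_1\le1$ and equal one on $B_4$, so that $\chi_1\bU^a=\bU^a$. Apply the multiplier $|\xi_1|^s\mathbf 1_{|\xi_1|\le k_0\lambda}$ to $\chi_1h(t_1)$. Since $\mathcal L$ and $\mathcal O$ preserve $\|\cdot\|_*$, and $\lambda^s\mathfrak n=\eta_n$, we obtain
\[
\begin{split}
\|\chi_1h(t_1)\|_{H^s}&\ge\eta_n\|f_\delta(\tau_1)\|_*-o(1)-(k_0\lambda)^sk_0^{-s}\mathfrak n\\
&\ge\eta_n\big(\|f(\tau_1)\|_*-3\big).
\end{split}
\]
By \eqref{false} and weak continuity in time, the left-hand side is at most $Cn$. This contradicts \eqref{big}. Proposition \ref{infl} and Theorem \ref{B} are proved.\qed

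\end{document}
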